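\documentclass{amsproc}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}

\title[Extreme boundaries and uniform property $\Gamma$]{Extreme tracial boundaries that force uniform property $\Gamma$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a simple separable unital nuclear infinite-dimensional C*-algebra, and let $X$ be the extreme boundary of its tracial state space. We prove that $A$ has uniform property $\Gamma$ if $X$ is a countable union of compact spaces with Haver's property C. In that case $\mathcal Z$-stability is equivalent to local weak comparison. Conversely, every Polish space which is not $\sigma$-compact, or which contains a Hilbert cube, is the extreme boundary of such an algebra without uniform property $\Gamma$. Hence a finite-dimensional Polish space forces uniform property $\Gamma$ if and only if it is $\sigma$-compact. We also obtain a non-trivial W*-bundle all of whose fibres are the hyperfinite II$_1$ factor.
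\end{abstract}

\maketitle

\section{Introduction}

The tracial state space $T(A)$ of a unital separable C*-algebra $A$, when nonempty, is a metrizable Choquet simplex. Its extreme boundary $\partial_eT(A)$ is a Polish space, and by a theorem of R. Haydon \cite{Ha} every nonempty Polish space is the extreme boundary of a simplex. This paper asks what the topology of $\partial_eT(A)$ alone implies about a simple nuclear $A$.

The question comes from the Toms--Winter conjecture, which predicts in particular that strict comparison implies $\mathcal Z$-stability for such algebras. In 2012, H. Matui and Y. Sato proved this when $\partial_eT(A)$ is finite \cite{MS}. E. Kirchberg and M. R{\o}rdam \cite{KR}, Y. Sato \cite{Sa}, and A. Toms, S. White and W. Winter \cite{TWW} treated compact finite-dimensional boundaries. In 2014, W. Zhang replaced compactness by a tightness condition \cite[Theorem 1.2]{Zh}. H. Lin later treated $\sigma$-compact countable-dimensional boundaries for algebras of stable rank one \cite{Li}. In 2026 the implication was proved with no condition on the traces, by OpenAI \cite{OA1,OA2} and by the combined work of H. Thiel \cite{Th} and S. Evington et al.\ \cite{EHSSTW}.

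The proofs in \cite{MS,KR,Sa,TWW,Zh} contain more than this implication. They show, without using comparison, that the condition on the boundary yields approximately central order zero maps $M_k\to A$ which are large in every trace. In current language, $A$ is uniformly McDuff, and so has uniform property $\Gamma$ \cite{CETWW,CETW}; see also \cite{ES}. This statement does not follow from the Toms--Winter conjecture, and it needs some hypothesis, because Toms has constructed a simple AH algebra without uniform property $\Gamma$ \cite{To}. The other recent criteria for uniform property $\Gamma$ \cite{Va,KT,OA2} concern the structure of the algebra rather than its boundary.

Our main theorem identifies the exact condition that should replace tightness.

\begin{thm}\label{main}
Let $X$ be a nonempty Polish space of finite covering dimension or, more generally, one whose compact subsets all have property C. The following conditions are equivalent:\\
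(1) every simple separable unital nuclear infinite-dimensional C*-algebra $A$ with $\partial_eT(A)\cong X$ has uniform property $\Gamma$;\\
(2) $X$ is $\sigma$-compact.
\end{thm}

Property C is recalled in Section 2. Both implications hold in a stronger form.

\begin{thm}\label{pos}
Let $A$ be a separable unital C*-algebra with $T(A)\neq\emptyset$ such that $\pi_\tau(A)''$ is a McDuff II$_1$ factor for every $\tau\in\partial_eT(A)$. If $\partial_eT(A)$ is a countable union of compact sets with property C, then $A$ is uniformly McDuff and has uniform property $\Gamma$.
\end{thm}

\begin{thm}\label{neg}
Let $X$ be a Polish space which is not $\sigma$-compact, or which contains a copy of the Hilbert cube. Then there is a simple separable unital infinite-dimensional ASH algebra $A$ with $\partial_eT(A)\cong X$ such that
\begin{equation}\label{var}
\min_{\tau\in T(A)}\bigl(\tau(a^2)-\tau(a)^2\bigr)\leq\tfrac12
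\quad\text{for every self-adjoint contraction }a\in A.
\end{equation}
In particular, $A$ does not have uniform property $\Gamma$.
\end{thm}

Theorem \ref{pos} covers the boundaries considered by Zhang (Remark \ref{tight}) and the $\sigma$-compact countable-dimensional ones considered by Lin. Theorem \ref{neg} shows that uniform property $\Gamma$ can fail when the boundary is zero-dimensional, and also when it is compact.

We record two consequences. The first weakens both the boundary hypothesis and the comparison hypothesis of \cite[Theorem 1.2]{Zh}. The equivalence of (1) and (2) in it is now known in general. The equivalence with (3) was proved in \cite{KR} for compact finite-dimensional boundaries.

\begin{cor}\label{Zst}
Let $A$ be a simple separable unital nuclear infinite-dimensional C*-algebra with $T(A)\ne\emptyset$. Suppose that $\partial_eT(A)$ is a countable union of compact sets with property C. The following conditions are equivalent:\\
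(1) $A$ is $\mathcal Z$-stable;\\
(2) $A$ has strict comparison;\\
(3) $A$ has local weak comparison.
\end{cor}

N. Ozawa proved that a strictly separable W*-bundle with fibres the hyperfinite II$_1$ factor $\mathcal R$ is trivial if its base is finite-dimensional \cite{Oz}. Whether this holds over every base has been an open question. It is discussed in \cite{Mo}, where non-trivial bundles with other fibres are constructed. The answer is negative.

\begin{cor}\label{bundle}
Let $X$ be a compact metrizable space. If $X$ has property C, then every strictly separable W*-bundle over $X$ with all fibres $\mathcal R$ is trivial. If $X$ contains a Hilbert cube, then there is a non-trivial such bundle over $X$.
\end{cor}

The same construction gives a counterexample to the Global Glimm Problem (Remark \ref{glimm}).

One case is not decided here. We do not know whether uniform property $\Gamma$ is forced by a $\sigma$-compact space that contains no Hilbert cube but has a compact subset without property C.

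Theorem \ref{pos} is proved by merging infinitely many order zero maps with summable errors and then applying Bauer's maximum principle (Section 4). For Theorem \ref{neg} we use the Segal conjecture to build matrix bundles in which every self-adjoint section is scalar at some point. Passing to a subalgebra keeps this property and makes the boundary zero-dimensional (Section 5). We then enlarge the boundary to $X$ and make the algebra simple (Section 6). Euler classes were brought to simple C*-algebras by J. Villadsen \cite{Vi}, and to uniform property $\Gamma$ by Toms \cite{To}. Other sources are named where they are used.

\section{Preliminaries and Notations}

\subsection{Uniform Property $\Gamma$}
Let $A$ be separable and unital. For nonempty $Y\subset T(A)$ put $\|a\|_{2,Y}=\sup_{\tau\in Y}\tau(a^*a)^{1/2}$. Fix a free ultrafilter $\omega$, and let $A^\omega$ be the quotient of $\ell^\infty(A)$ by the sequences with $\lim_\omega\|a_n\|_{2,T(A)}=0$. A limit trace on $A^\omega$ is a trace $(a_n)\mapsto\lim_\omega\tau_n(a_n)$ with $\tau_n\in T(A)$.

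The algebra $A$ has \emph{uniform property $\Gamma$} if for each $k$ there are projections $p_1,\dots,p_k\in A^\omega\cap A'$ with sum $1$ such that $\tau(ap_i)=\tau(a)/k$ for all $a\in A$ and all limit traces $\tau$. It is \emph{uniformly McDuff} if each $M_k$ embeds unitally in $A^\omega\cap A'$. The second property implies the first, by uniqueness of the trace on $M_k$. Lifting $p_1-p_2$ for $k=2$ shows that uniform property $\Gamma$ is incompatible with \eqref{var}.

\subsection{Comparison}
Put $d_\tau(a)=\lim_n\tau(a^{1/n})$. A simple unital nuclear $A$ with $T(A)\neq\emptyset$ has \emph{local weak comparison} \cite[Definition 2.1]{KR} if there is $\gamma\geq1$ such that $a\precsim b$ whenever $a,b\in A_+$ and $\gamma\sup_\tau d_\tau(a)<\inf_\tau d_\tau(b)$. Strict comparison implies this with $\gamma=1$.

\subsection{Order Zero Maps}
All order zero maps are completely positive and contractive. For sets $S,S'$ of contractions put
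\[
c(S,S')=\sup\{\|ab-ba\|:a\in S,\ b\in S'\}.
\]
For an order zero map $\phi:M_k\to A$, let $R(\phi)$ be the image of the unit ball. This is a compact self-adjoint set, and we abbreviate $c(R(\phi),S)$ to $c(\phi,S)$.

\begin{dfn}
A set $Y\subset T(A)$ is a \emph{McDuff set} if for every $k\geq 2$, every compact set $G\subset A$ of contractions and every $\eps>0$, there is an order zero map $\phi:M_k\to A$ with $c(\phi,G)\leq\eps$ and $\tau(1-\phi(1))\leq\eps$ for all $\tau\in Y$.
\end{dfn}

A unital order zero map is a $*$-homomorphism. So if $T(A)$ is a McDuff set, then $A$ is uniformly McDuff.

\subsection{Property C and Tightness}
A metrizable space has \emph{property C} if for every sequence of open covers $\mathcal U_n$ there are families $\mathcal V_n$ of pairwise disjoint open sets such that each member of $\mathcal V_n$ lies in a member of $\mathcal U_n$ and $\bigcup_n\mathcal V_n$ is a cover. Finite-dimensional and countable-dimensional separable metrizable spaces have property C \cite{AG}.

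\begin{rem}\label{tight}
Let $X=\partial_eT(A)$, and let $\mu_\tau$ be the measure on $X$ representing $\tau$. Zhang's tightness condition provides a compact $K\subset X$ with $\mu_\tau(K)\geq1/2$ for all $\tau\in\overline X\setminus X$. The function $\tau\mapsto\mu_\tau(K)$ is the upper envelope of $\chi_K$, so it is upper semicontinuous. Hence
\[
C=\{\tau\in\overline X:\mu_\tau(K)\geq1/2\}=(\overline X\setminus X)\cup K
\]
is compact, and $X=K\cup(\overline X\setminus C)$ is $\sigma$-compact.
\end{rem}

\subsection{Euler Classes}
Let $G$ be a finite group, $U$ a real representation of $G$ and $T$ a pointed $G$-complex. We write $\pi_G^U(T)$ for the group of stable $G$-maps $T\to S^U$. It is a module over the Burnside ring of $G$, and is finitely generated as a group when $T$ is finite.

Let $E$ be a real $G$-vector bundle over a closed $G$-manifold $Y$. Choose $E^\perp$ with $E\oplus E^\perp=Y\times U$, and let $T$ be the Thom space of $E^\perp$. The projection $E^\perp\to U$ extends to a map $T\to S^U$. Its class $\gamma_G(E)\in\pi^U_G(T)$ is the \emph{stable cohomotopy Euler class} of $E$; see \cite{CJ}. Up to canonical isomorphism the group and the class do not depend on $E^\perp$, and they are natural in $Y$ and $G$. For trivial $G$ we write $\gamma(E)$. If $E$ has a nowhere zero section $s$, then $v\mapsto v+ts$, $t\in[0,\infty]$, is a null-homotopy, so $\gamma(E)=0$.

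\section{Some Useful Results}

We begin with the published results that we quote.

\begin{lem}[\cite{Lo,WZ}]\label{lift}
Order zero maps on a finite-dimensional C*-algebra $E$ correspond to $*$-homomorphisms on $C_0((0,1],E)$. They lift to order zero maps along any quotient map.
\end{lem}

\begin{thm}[{\cite[Section 5]{KR}}]\label{SI}
Let $A$ be simple, separable, unital, nuclear and infinite-dimensional, with $T(A)\neq\emptyset$ and local weak comparison. Suppose there are order zero maps $\phi_n:M_2\to A$ with $\|[\phi_n(x),a]\|\to0$ for all $x,a$ and $\|1-\phi_n(1)\|_{2,T(A)}\to0$. Then $A$ is $\mathcal Z$-stable.
\end{thm}

\begin{thm}[The Segal conjecture; \cite{Ca,AHJM}]\label{segal}
Let $G$ be a finite group, $I$ the augmentation ideal of its Burnside ring, and $T$ a finite pointed $G$-complex. Then $\pi_G^U(T)\to\pi_G^U(EG_+\wedge T)$ is the $I$-adic completion. In particular its kernel is $\bigcap_mI^m\pi_G^U(T)$.
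\end{thm}

In the next two lemmas $A$ is separable and unital, and $A_\infty=\ell^\infty(A)/c_0(A)$. For nonempty $Y\subset T(A)$, let $J_Y\subset\ell^\infty(A)$ be the ideal of sequences with $\|a_n\|_{2,Y}\to0$. The first lemma is the argument of \cite[Theorem 3.3]{KR} for an arbitrary set of traces.

\begin{lem}\label{central}
Let $E$ be finite-dimensional, and let $\phi_n:E\to A$ be order zero maps with $\|[\phi_n(x),a]\|_{2,Y}\to0$ for all $x\in E$, $a\in A$. Then there are order zero maps $\psi_m:E\to A$ and indices $n(m)\to\infty$ such that, for all $x$ and $a$,
\[
\|[\psi_m(x),a]\|\to0,\qquad\|\psi_m(x)-\phi_{n(m)}(x)\|_{2,Y}\to0 .
\]
\end{lem}

\begin{proof}
Let $\phi=(\phi_n)$ and $C=C^*(A,\phi(E))\subset\ell^\infty(A)$. Let $(u_m)$ be an approximate unit of $C\cap J_Y$ which is quasicentral in $C$. Put $\theta_m(x)=(1-u_m)^{1/2}\phi(x)(1-u_m)^{1/2}$. Since $[\phi(x),a]\in C\cap J_Y$, we have $\|[\theta_m(x),a]\|\to0$. Also $\|\theta_m(x)\theta_m(y)\|\to0$ for orthogonal positive $x,y$.

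Choose $n(m)\geq m$ so that the $n(m)$-th coordinate of $u_m$ has $\|\cdot\|_{2,Y}$ at most $1/m$. The $n(m)$-th coordinates of the maps $\theta_m$ define an order zero map $E\to A_\infty\cap A'$. Lift it by Lemma \ref{lift}.
\end{proof}

\begin{lem}\label{local}
(1) If $\pi_\tau(A)''$ is a McDuff II$_1$ factor, then $\{\tau\}$ is a McDuff set.\\
(2) Let $K_1,\dots,K_r$ be disjoint compact subsets of $\partial_eT(A)$. Then there are pairwise orthogonal positive contractions $e_i=(e_{i,m})_m\in A_\infty\cap A'$ with $\sup_{\tau\in K_i}\tau(1-e_{i,m})\to0$ for each $i$.
\end{lem}

\begin{proof}
(1) By Kaplansky's density theorem there is a unital $*$-homomorphism $M_k\to\ell^\infty(A)/J_{\{\tau\}}$ commuting with $A$. Apply Lemmas \ref{lift} and \ref{central}.

(2) Let $Y=\bigcup_iK_i$. By \cite[Theorem 11.14]{Go}, the indicator function of $K_i$ on $Y$ extends to a continuous affine $f_i:T(A)\to[0,1]$. We claim that $f_i$ is a uniform limit of functions $\tau\mapsto\tau(e)$ with $e$ a positive contraction. If not, the Hahn--Banach theorem gives a self-adjoint tracial functional $\rho=\rho_+-\rho_-$ with $\rho(f_i)>\sup_e\rho(e)=\|\rho_+\|$. This is impossible, since $\rho_\pm$ are positive multiples of tracial states or zero, and $0\leq f_i\leq1$.

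The approximating contractions tend to $1$ in $\|\cdot\|_{2,K_i}$ and to $0$ in $\|\cdot\|_{2,K_j}$ for $j\ne i$. So they define a $*$-homomorphism from $\mathbb C^r$ into the centre of $\ell^\infty(A)/J_Y$. Apply Lemmas \ref{lift} and \ref{central}.
\end{proof}

\section{Order Zero Maps on $\sigma$-compact Extreme Boundaries}

In this section $A$ is separable and unital and $k\geq2$ is fixed. The first lemma merges two almost commuting order zero maps so that their defects multiply. Combining commuting order zero maps is the method of \cite{KR,Sa,TWW}. What matters here is that $\delta$ depends only on $\eps$ and $k$.

\begin{lem}\label{merge}
For every $\eps>0$ there is $\delta(\eps)>0$ with the following property. If $\phi,\psi$ are order zero maps from $M_k$ into a unital C*-algebra and $c(\phi,\psi)\leq\delta(\eps)$, then there is an order zero map $\theta$ such that:\\
(1) $\|(1-\theta(1))-(1-\phi(1))^{1/2}(1-\psi(1))(1-\phi(1))^{1/2}\|\leq\eps$;\\
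(2) $c(\theta,a)\leq\eps$ for every contraction $a$ with $c(\phi,a),c(\psi,a)\leq\delta(\eps)$.
\end{lem}

\begin{proof}
Let $D$ be the unitization of $C_0((0,1],M_k)$. Then $D\otimes D$ is the algebra of continuous $f:[0,1]^2\to M_k\otimes M_k$ with $f(s,0)\in M_k\otimes1$ and $f(0,t)\in1\otimes M_k$. Let $(u_r)_{r\in[0,1]}$ be a path of unitaries from $1$ to the tensor flip. Put
\[
\xi(x)(s,t)=(s+t-st)\,u_{t/(s+t)}(x\otimes1)u_{t/(s+t)}^*,\qquad\xi(x)(0,0)=0 .
\]
This is an order zero map $M_k\to D\otimes D$ with $1-\xi(1)=(1-s)(1-t)$.

Suppose that for each $n$ the value $\delta=1/n$ fails, as witnessed by $\phi_n,\psi_n:M_k\to A_n$. In $\prod A_n/\bigoplus A_n$ the maps $(\phi_n)$ and $(\psi_n)$ commute, so they induce a unital $*$-homomorphism $\pi$ on $D\otimes D$. Lift $\pi\circ\xi$ to order zero maps $\theta_n$. Then (1) holds for large $n$. So for large $n$ there are contractions $a_n$ with $c(\phi_n,a_n),c(\psi_n,a_n)\leq1/n$ and $c(\theta_n,a_n)>\eps$. But $(a_n)$ commutes with a self-adjoint generating set of $\pi(D\otimes D)$, hence with the range of $\pi\circ\xi$. This is a contradiction.
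\end{proof}

Given $\eps>0$, define
\begin{equation}\label{epsn}
\eps_1=\eps/2,\qquad\eps_{n+1}=\min\{\delta(\eps_n),\eps_n/2\}.
\end{equation}
Given order zero maps $\phi_1,\phi_2,\dots$, put $b_n=(1-\phi_n(1))^{1/2}$ and $d_n=b_1\cdots b_nb_n\cdots b_1$. The sequence $(d_n)$ is decreasing, so the trace identity gives
\begin{equation}\label{dn}
\tau(d_N)\leq\tau(d_n)\leq\tau(1-\phi_n(1))\qquad(n\leq N,\ \tau\in T(A)).
\end{equation}

\begin{lem}\label{iterate}
Let $G$ be a set of contractions, and let $\phi_1,\dots,\phi_N:M_k\to A$ be order zero maps. Suppose that $c(\phi_n,G_n)\leq\eps_{n+1}$ for each $n$, where $G_n=G\cup R(\phi_1)\cup\dots\cup R(\phi_{n-1})$. Then there is an order zero map $\theta$ with $c(\theta,G)\leq\eps$ and $\|1-\theta(1)-d_N\|\leq\eps$.
\end{lem}

\begin{proof}
We construct $\theta_n$ with $c(\theta_n,G_n)\leq\eps_n$ by downward induction, starting from $\theta_N=\phi_N$. Suppose $\theta_{n+1}$ is given. Since $G_{n+1}=G_n\cup R(\phi_n)$, the three numbers $c(\theta_{n+1},\phi_n)$, $c(\theta_{n+1},G_n)$ and $c(\phi_n,G_n)$ are at most $\eps_{n+1}\leq\delta(\eps_n)$. Lemma \ref{merge} gives $\theta_n$ with $c(\theta_n,G_n)\leq\eps_n$ and
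\[
\|(1-\theta_n(1))-b_n(1-\theta_{n+1}(1))b_n\|\leq\eps_n.
\]
Since $\sum_n\eps_n\leq\eps$, the map $\theta=\theta_1$ is as required.
\end{proof}

The tolerances \eqref{epsn} do not depend on $N$. We may therefore choose the maps $\phi_n$ first and decide where to stop afterwards.

\begin{prop}\label{union}
If $\partial_eT(A)$ is a countable union of McDuff sets $Y_n$, then $T(A)$ is a McDuff set.
\end{prop}

\begin{proof}
Fix a compact set $G$ of contractions and $\eps>0$. Choose inductively $\phi_n$ with $c(\phi_n,G_n)\leq\eps_{n+1}$ and $\tau(1-\phi_n(1))<\eps$ on $Y_n$. The functions $f_N(\tau)=\tau(d_N)$ are continuous, affine and decreasing in $N$. Their infimum $f$ is affine and upper semicontinuous, and $f<\eps$ on $\partial_eT(A)$ by \eqref{dn}. By Bauer's maximum principle $f$ attains its maximum at an extreme point, so $f<\eps$ on $T(A)$.

The increasing open sets $\{f_N<\eps\}$ thus cover $T(A)$, and one of them is all of $T(A)$. For this $N$, Lemma \ref{iterate} gives $\theta$ with $c(\theta,G)\leq\eps$ and $\tau(1-\theta(1))\leq2\eps$ for all $\tau\in T(A)$.
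\end{proof}

\begin{lem}\label{patch}
Let $K_1,\dots,K_r\subset\partial_eT(A)$ be disjoint compact sets, and let $\phi_1,\dots,\phi_r:M_k\to A$ be order zero maps. For every compact set $G$ of contractions and every $\eta>0$ there is an order zero map $\psi$ with
\begin{align*}
c(\psi,a)&\leq\max_ic(\phi_i,a)+\eta&&(a\in G),\\
\tau(\psi(1))&\geq\tau(\phi_i(1))-\eta&&(\tau\in K_i).
\end{align*}
\end{lem}

\begin{proof}
Take $e_i$ as in Lemma \ref{local}(2). Then $\Psi(x)=\sum_ie_i\phi_i(x)$ is an order zero map into $A_\infty$. By orthogonality,
\[
\|[\Psi(x),a]\|=\Bigl\|\sum_ie_i[\phi_i(x),a]\Bigr\|\leq\max_i\|[\phi_i(x),a]\|.
\]
Moreover, for every $\tau$ and $i$,
\[
\sum_j\tau(e_{j,m}\phi_j(1))\geq\tau(e_{i,m}\phi_i(1))\geq\tau(\phi_i(1))-\tau(1-e_{i,m}).
\]
Lift $\Psi$ to a sequence of order zero maps. As $G$ is compact, a sufficiently late term will do.
\end{proof}

\begin{prop}\label{Cspace}
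Let $K\subset\partial_eT(A)$ be compact with property C. Suppose that $\pi_\tau(A)''$ is a McDuff II$_1$ factor for all $\tau\in K$. Then $K$ is a McDuff set.
\end{prop}

\begin{proof}
Fix $G$ and $\eps$, and put $H_1=G$. By Lemma \ref{local}(1) and compactness, choose inductively finite families $\Phi_n$ of order zero maps and compact sets $H_n$ such that:
\begin{itemize}
\item $c(\phi,H_n)\leq\eps_{n+1}/3$ for $\phi\in\Phi_n$;
\item the open sets $U_\phi=\{\tau\in K:\tau(1-\phi(1))<\eps\}$, $\phi\in\Phi_n$, cover $K$;
\item $H_{n+1}=H_n\cup\bigcup_{\phi\in\Phi_n}R(\phi)$.
\end{itemize}
Apply property C to these covers, pass to a finite subcover and shrink it to a closed cover. This gives $N$ and compact sets $K_{n,\phi}\subset U_\phi$, for $n\leq N$ and $\phi\in\Phi_n$, which cover $K$ and are pairwise disjoint for each fixed $n$.

Let $\eta=\eps_{N+1}/3$. For $n=1,\dots,N$ in turn, apply Lemma \ref{patch} to the pairs $(K_{n,\phi},\phi)$ and the compact set $H_{N+1}\cup R(\psi_1)\cup\dots\cup R(\psi_{n-1})$. Call the resulting map $\psi_n$. Then $c(\psi_n,G)\leq\eps_{n+1}$, and for $j<n$,
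\[
c(\psi_n,\psi_j)\leq\max_{\phi\in\Phi_n}c(\phi,\psi_j)+\eta\leq\max_{\phi\in\Phi_n,\ \phi'\in\Phi_j}c(\phi,\phi')+2\eta\leq\eps_{n+1}.
\]
Each $\tau\in K$ lies in some $K_{n,\phi}$, and then $\tau(1-\psi_n(1))\leq2\eps$. Lemma \ref{iterate} and \eqref{dn} give $\theta$ with $c(\theta,G)\leq\eps$ and $\tau(1-\theta(1))\leq3\eps$ on $K$.
\end{proof}

\section{Obstructions on Compact and Zero-dimensional Extreme Boundaries}

Let $Q\subset SU(2)$ be the quaternion group of order $8$. It acts on $\mathbb C^2$, and freely on the unit sphere $S^{4N-1}$ of $\mathbb H^N$. Under conjugation, each Pauli matrix $\sigma_x,\sigma_y,\sigma_z$ spans a non-trivial one-dimensional real representation of $Q$. So the space $V$ of traceless self-adjoint $2\times2$ matrices satisfies $V^Q=0$.

The next lemma is a Borsuk--Ulam theorem with parameters. The use of the Segal conjecture for such theorems is due to T. Bartsch \cite{Ba}. V. Dol'nikov and R. Karasev \cite{DK} applied theorems of this kind to make quadratic forms scalar.

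\begin{lem}\label{BU}
Let $E$ and $H$ be real vector bundles over a closed manifold $Y$, and suppose that $\gamma(E)$ is not divisible by $2$. Then for some $N$ the Euler class of the bundle
\[
\bigl(S^{4N-1}\times(E\oplus(H\otimes V))\bigr)/Q\longrightarrow(S^{4N-1}/Q)\times Y
\]
is not divisible by $2$.
\end{lem}

\begin{proof}
Let $Q$ act trivially on $Y$, $E$ and $H$. Choose complements with $E\oplus E^\perp=Y\times\mathbb R^a$ and $H\oplus H^\perp=Y\times\mathbb R^b$. Let $T$ be the Thom space of $E^\perp\oplus(H^\perp\otimes V)$, let $U=\mathbb R^a\oplus V^b$, and let
\[
\gamma=\gamma_Q(E\oplus(H\otimes V))\in\pi_Q^U(T).
\]
Write $\mathrm{fix}$ for the homomorphism that restricts a stable $Q$-map to the $Q$-fixed points. Since $V^Q=0$, the space $T^Q$ is the Thom space of $E^\perp$, and $\mathrm{fix}(\gamma)=\gamma(E)$. For $s$ in the Burnside ring we have $\mathrm{fix}(sx)=|s^Q|\,\mathrm{fix}(x)$. As $Q$ is a $2$-group, $|s^Q|\equiv|s|\pmod2$. So $|s^Q|$ is even for $s\in I$.

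Let $q:\mathbb{RP}^2\to S^2$ be the collapse map, with trivial action. We use the exact sequence of the cofibration $S^1\xrightarrow{2}S^1\to\mathbb{RP}^2$. It shows, equivariantly or not, that a class $x$ on a finite complex $T'$ is divisible by $2$ exactly when $x\wedge q=0$. It also shows that all the stable cohomotopy groups of $T'\wedge\mathbb{RP}^2$ are finite and annihilated by $4$.

Suppose the conclusion fails for every $N$. Pulling back along the quotient maps, we see that the image of $\gamma$ in $\pi_Q^U(S^{4N-1}_+\wedge T)$ is divisible by $2$ for every $N$. So $\gamma\wedge q$ vanishes on every $S^{4N-1}_+\wedge T\wedge\mathbb{RP}^2$. The union of the spheres is $EQ$, and the $\lim^1$ term in the Milnor sequence vanishes because the groups are finite. Hence $\gamma\wedge q$ vanishes on $EQ_+\wedge T\wedge\mathbb{RP}^2$.

By Theorem \ref{segal}, $\gamma\wedge q\in I^2\pi_Q^{U+2}(T\wedge\mathbb{RP}^2)$. Therefore $\gamma(E)\wedge q=\mathrm{fix}(\gamma\wedge q)$ is divisible by $4$, and so is zero. This means that $\gamma(E)$ is divisible by $2$, a contradiction.
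\end{proof}

\begin{prop}\label{scalar}
There are integers $N_1,N_2,\dots$ with the following property. Let $Y_j=S^{4N_j-1}/Q$, and let $W_j=S^{4N_j-1}\times_Q\mathbb C^2$. Then for every $n$, every self-adjoint section of $\End(W_1\otimes\dots\otimes W_n)$ over $Y_1\times\dots\times Y_n$ is scalar at some point.
\end{prop}

\begin{proof}
Let $H_n$ be the bundle of self-adjoint endomorphisms of $W_1\otimes\dots\otimes W_n$, and let $E_n\subset H_n$ be its traceless part. Then $E_0$ is the zero bundle over a point, and $\gamma(E_0)=1\in\mathbb Z$. The bundle $E_{n+1}$ is the one in Lemma \ref{BU} for $E=E_n$, $H=H_n$ and $N=N_{n+1}$. So the $N_j$ can be chosen inductively to make every $\gamma(E_n)$ indivisible by $2$, and in particular nonzero. The traceless part of a self-adjoint section must then vanish somewhere.
\end{proof}

We isolate the properties that will be used in the next section.

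\begin{dfn}\label{seed}
A \emph{seed} is a unital C*-algebra $B$ which is the closure of an increasing union of separable unital subhomogeneous subalgebras $B_n$ such that:\\
(S1) some matrix algebra over $B_n$ contains a full projection $e_n$ on which the unnormalized extensions of all $\tau\in T(B_n)$ take the same value $t_n$, and $t_n\to0$;\\
(S2) for every self-adjoint $b\in B_n$ there is $\tau\in T(B)$ with $\tau((b-\tau(b))^2)=0$.
\end{dfn}

Let $K=\prod_jY_j$, and regard each $W_j$ as a bundle over $K$.

\begin{prop}\label{seeds}
There is a seed $D$ with $\partial_eT(D)\cong K$. There is also a seed $B$ such that $\partial_eT(B)$ is zero-dimensional. Each has more than one tracial state.
\end{prop}

\begin{proof}
Local sections of the covering $S^{4N_j-1}\to Y_j$ give local trivializations of $W_j$; we use only these. Conjugation by $Q$ preserves the diagonal matrices, so they form a subbundle $C_j\subset\End(W_j)$. Let $Z_j\subset K$ be closed sets, with $Z_j=\emptyset$ for odd $j$. Put
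\[
F_j(y)=\begin{cases}(C_j)_y,&y\in Z_j,\\ \End(W_j)_y,&y\notin Z_j.\end{cases}
\]
Let $B_n$ be the algebra of continuous sections $b$ of $\End(W_1\otimes\dots\otimes W_n)$ over $K$ with $b(y)\in F_1(y)\otimes\dots\otimes F_n(y)$ for all $y$. Let $B$ be the inductive limit under $b\mapsto b\otimes1$.

Let $W'$ be the tensor product of the $W_j$ with $j\leq n$ odd. The algebra $B_n$ unitally contains all sections of $\End(W')$. A trivial line subbundle of some $W'\oplus\dots\oplus W'$ gives (S1), with $t_n=1/\operatorname{rank}W'$. For each $y\in K$, the normalized trace of the value at $y$ is a tracial state on $B$, and different points give different states. Restricting $b$ to a slice $Y_1\times\dots\times Y_n\times\{*\}$ and using Proposition \ref{scalar} gives (S2). So $B$ is a seed.

The algebra $C(K)$ is central in $B$. Since the $Z_j$ are closed, the fibre of $B$ at $y$ is the whole of $\bigotimes_jF_j(y)$. So an extreme trace $\tau$ factors through the fibre at a point $p(\tau)$, and $p:\partial_eT(B)\to K$ is continuous. On that fibre, $\tau$ is the product of the normalized traces on the factors $M_2$ and of characters on the factors $\mathbb C^2$. If all $Z_j$ are empty, then the extreme traces are exactly the normalized traces at the points of $K$. This gives the seed $D$.

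Now let $(O_m)$ be a base of $K$, and take $Z_{2m}=K\setminus O_m$. Let $O\subset K$ be an open set over which $W_j$ is trivialized. For $\tau\in p^{-1}(O)$ let $\chi_j(\tau)$ be the value of $\tau$ on the element $\sigma_z\in F_j(p(\tau))$. It equals $\pm1$ if $p(\tau)\in Z_j$, and $0$ otherwise. For $g\in C_0(O)$ we have $g\sigma_z\in B$ and $\tau(g\sigma_z)=g(p(\tau))\chi_j(\tau)$. So $\chi_j$ is continuous on $p^{-1}(O)$. It follows that every $p^{-1}(Z_j)$ is clopen, and hence so is every $p^{-1}(O_m)$. For $O_m\subset O$, the level sets of $\chi_j$ in $p^{-1}(O_m)$ are also clopen.

These clopen sets generate the topology. Indeed, $B_n$ is spanned by elements $g\,s_1\otimes\dots\otimes s_n$ of the following kind: $W_1,\dots,W_n$ are trivialized over $O$, $g\in C_0(O)$, $s_j\in\{1,\sigma_x,\sigma_y,\sigma_z\}$, and $g$ vanishes on $Z_j$ whenever $s_j\in\{\sigma_x,\sigma_y\}$. As a function of $\tau\in\partial_eT(B)$, the trace of such an element is either zero or $g\circ p$ times a product of functions $\chi_j$. In both cases it is continuous for the topology generated by our clopen sets. Thus $\partial_eT(B)$ is zero-dimensional.
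\end{proof}

\begin{rem}\label{glimm}
Every irreducible representation of $D$ factors through a fibre $M_{2^\infty}$, so $D$ has no nonzero elementary ideal-quotients. However, $D$ does not contain two orthogonal full positive elements $a,b$. If it did, $a-b$ would be non-scalar in every fibre. Its variance would then be bounded below on the compact space $K$, contrary to (S2) and the density of $\bigcup_nB_n$. So $D$ is nowhere scattered and fails the Global Glimm Property. This answers the Global Glimm Problem \cite{TV}, \cite[Problem LXXIII]{STW} in the negative.
\end{rem}

\begin{rem}
For Remark \ref{glimm} alone there is an elementary substitute for Proposition \ref{scalar}. Let $(\mathbb Z/2)^2$ act on $M_2$ by conjugation with Pauli matrices, and take the associated $M_2$-bundle over $\mathbb{RP}^{2^{2j-2}}\times\mathbb{RP}^{2^{2j-1}}$ as the $j$-th factor. The traceless self-adjoint part of the tensor product of the first $n$ factors has top Stiefel--Whitney class
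\[
\prod_{\emptyset\neq S\subset\{1,\dots,2n\}}\ \sum_{i\in S}x_i .
\]
Its leading monomial $\prod_ix_i^{2^{i-1}}$ is nonzero; this computation is familiar from mass partition problems \cite{Ra}. We used the Segal conjecture in order to have endomorphism bundles of vector bundles, which provide (S1).
\end{rem}

\section{Simple C*-algebras with Prescribed Extreme Boundaries}

Let $F$ be a metrizable Choquet simplex. We say that $\Delta$ is \emph{obtained from $F$ by adding vertices} if $\Delta=\varprojlim\Delta^{(n)}$, where $\Delta^{(0)}=F$, each $\Delta^{(n)}$ is the direct convex sum of $\Delta^{(n-1)}$ and at most one new vertex, and each connecting map is an affine retraction onto $\Delta^{(n-1)}$. This is the description of simplices in \cite{LL}, with $F$ in place of a point. Each $\Delta^{(n)}$ is naturally a closed face of $\Delta$, and the union of these faces is dense.

The next proposition is a relative form of Haydon's theorem \cite{Ha}.

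\begin{prop}\label{haydon}
Let $F$ be a metrizable Choquet simplex with more than one point. Let $X$ be a Polish space containing $X_0=\partial_eF$ as a closed subspace. Then there is $\Delta$, obtained from $F$ by adding vertices, with $\partial_e\Delta\cong X$.
\end{prop}

\begin{proof}
We shall embed $X$ in a compact space $L$ and construct a continuous map $\Theta:L\to\Delta$ which carries $X$ homeomorphically onto $\partial_e\Delta$.

\emph{Step 1: the space $L$.} Give $X$ a metric bounded by $1$. Put $U=X\setminus X_0$ and $t(x)=\operatorname{dist}(x,X_0)$. Dugundji's formula extends the inclusion $X_0\to F$ to a continuous map $r:X\to F$ such that $r(x)$ is a finite convex combination of points of $X_0$ within distance $3t(x)$ of $x$. Let $h:X\to[0,1]^{\mathbb N}$ be an embedding, and put
\[
\iota(x)=(r(x),t(x),t(x)h(x))\in F\times[0,1]\times[0,1]^{\mathbb N}.
\]
We check that $\iota$ is an embedding. Suppose $\iota(x_n)\to\iota(x)$. If $x\in U$, then $h(x_n)\to h(x)$. If $x\in X_0$, then $t(x_n)\to0$ and $r(x_n)\to x$. Since $x$ is extreme, the measures defining $r(x_n)$ converge to $\delta_x$, so some points of their supports converge to $x$. In both cases $x_n\to x$.

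Identify $X$ with $\iota(X)$ and $F$ with $F\times\{0\}\times\{0\}$. Let $L=F\cup\overline X$, with a compatible metric. Then $X\cap F=X_0$, and $U$ is a dense $G_\delta$ subset of $L\setminus F$. Write $U=\bigcap_jO_j$ with $L\setminus F=O_1\supset O_2\supset\cdots$ open. Let $r,t$ also denote the first two coordinates on $L$. Fix a non-extreme point $c\in F$, and put $\Theta_0=(1-t)r+tc$. Then $\Theta_0:L\to F$ is a retraction, and $\Theta_0(y)$ is extreme only for $y\in X_0$.

\emph{Step 2: the vertices.} Embed $F$ affinely and homeomorphically in a hyperplane, not through $0$, of a real Hilbert space $\mathcal H$, in such a way that the linear functionals are dense in $\Aff(F)$. Let $\mathcal V=\mathcal H\oplus_1\ell^1(U)$, with unit vectors $v_z$ for $z\in U$. For $j\geq1$ we construct countable sets $Z_j\subset U$ and maps $\Theta_j:L\to\mathcal V$. At stage $j$ the set
\[
\Omega_j=O_j\setminus(Z_1\cup\dots\cup Z_{j-1})
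\]
is open, and $\Theta_{j-1}$ is norm continuous on it.

Choose a countable locally finite partition of unity on $\Omega_j$ by nonzero functions with compact supports. Make the supports so small that their diameters, and the oscillations of $\Theta_{j-1}$ on them, are at most $2^{-j-1}$. Require also that each diameter is at most the distance from the support to $L\setminus\Omega_j$. By local finiteness, only finitely many diameters then exceed any given positive number. For each function pick a point of $U$ where it is positive, and add together the functions that receive the same point. This gives a closed discrete subset $Z_j$ of $\Omega_j$ and a partition of unity $(g_z)_{z\in Z_j}$ with $g_z(z)>0$. The diameters and oscillations have at most doubled.

Choose continuous $b_z:L\to[0,1]$ with disjoint supports inside $\{g_z>0\}$, such that $b_z=1$ exactly at $z$. Put
\[
w_z=b_z+(1-2^{-j})\Bigl(1-\sum_{u\in Z_j}b_u\Bigr)g_z,\qquad
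\Theta_j=\Bigl(1-\sum_{z\in Z_j}w_z\Bigr)\Theta_{j-1}+\sum_{z\in Z_j}w_zv_z .
\]
Then $w_z\in C(L)$, $\supp w_z\subset\supp g_z$ and $w_z(z)=1$. On $\Omega_j$ we have $1-2^{-j}\leq\sum_zw_z\leq1$, and the sum equals $1$ only on $Z_j$. Off $\Omega_j$ we have $\Theta_j=\Theta_{j-1}$. The map $\Theta_j$ is norm continuous on $\Omega_j$, and $\Omega_{j+1}=O_{j+1}\cap(\Omega_j\setminus Z_j)$ is open, so the induction continues.

Let $Z=\bigcup_jZ_j$. For $z\in Z_j$ put $a_z=\Theta_{j-1}(z)$. This is a convex combination of a point of $F$ and finitely many $v_u$ with $u\in Z_1\cup\dots\cup Z_{j-1}$. Enumerate $Z$ so that these $u$ always precede $z$. Add the vertices $v_z$ to $F$ in this order, retracting $v_z$ to $a_z$, and let $\Delta$ be the inverse limit. Each $\Theta_j$ takes values in $\bigcup_n\Delta^{(n)}\subset\Delta$.

\emph{Step 3: the map $\Theta$.} Call $f\in\mathcal V^*$ \emph{harmonic at $z$} if $f(v_z)=f(a_z)$. Let $\mathcal E$ be the space of $f$ that are harmonic at all but finitely many $z\in Z$. On $\bigcup_n\Delta^{(n)}$, such an $f$ factors through the retraction onto some $\Delta^{(m)}$, so it defines an element of $\Aff(\Delta)$. Any functional on $\mathcal H$, together with any values on the first $m$ vertices, extends to an element of $\mathcal E$. Hence $\mathcal E$ gives a dense subspace of $\Aff(\Delta)$.

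For $f\in\mathcal E$ we have
\[
f\Theta_j-f\Theta_{j-1}=\sum_{z\in Z_j}w_z\cdot\bigl(f(v_z)-f\Theta_{j-1}\bigr).
\]
If $f$ is harmonic at $z$, the term for $z$ is bounded by $w_z$ times the oscillation of $f\Theta_{j-1}$ on $\supp w_z$. If $f\Theta_{j-1}$ is continuous on $L$, then the series converges uniformly, because the diameters of the supports tend to $0$. By induction every $f\Theta_j$ is continuous on $L$. The same bound gives
\begin{equation}\label{harm}
\|f\Theta_j-f\Theta_{j-1}\|_\infty\leq2^{-j}\|f\|\quad\text{if $f$ is harmonic on all of $Z_j$.}
\end{equation}
Therefore the maps $\Theta_j:L\to\Delta$ converge to a continuous map $\Theta:L\to\Delta$. The compact set $\Theta(L)$ contains $F$ and every $v_z=\Theta(z)$, so its closed convex hull is $\Delta$. Hence every point of $\Delta$ is the barycentre of a measure on $\Theta(L)$, and $\partial_e\Delta\subset\Theta(L)$.

\emph{Step 4: the extreme points.} If $y\in\Omega_j\setminus Z_j$, then $\Theta_j(y)$ is a proper convex combination of two distinct points. By induction, $\Theta_j(y)$ is extreme exactly when $y\in X_0\cup Z_1\cup\dots\cup Z_j$. If $y\notin\bigcap_j\Omega_j=U\setminus Z$, then $\Theta(y)=\Theta_j(y)$ for large $j$. For such $y$, the point $\Theta(y)$ is therefore extreme exactly when $y\in X_0\cup Z$. The map $\Theta$ is clearly injective on $X_0\cup Z$.

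Now let $x\in U\setminus Z$. For each $j$ let $S_j=\{z\in Z_j:w_z(x)>0\}$, a finite set. Define $f_j\in\mathcal E$ to be $1$ on $v_z$ for $z\in S_j$, harmonic on $Z_i$ for all $i>j$, and $0$ on $\mathcal H$ and on all remaining unit vectors. Then $0\leq f_j\leq1$ on $\Delta$, $\|f_j\|=1$, and $f_j\Theta_j=\sum_{z\in S_j}w_z$. By \eqref{harm},
\[
f_j\Theta(x)\geq1-2^{1-j},\qquad f_j\Theta(y)\leq2^{-j}\quad\text{if }\operatorname{dist}(x,y)>2^{-j}.
\]
Let $\mu$ be a probability measure on $L$ such that $\Theta_*\mu$ has barycentre $\Theta(x)$. Integrating $f_j\Theta$ shows that the closed ball of radius $2^{-j}$ about $x$ has measure at least $1-3\cdot2^{-j}$. So $\mu=\delta_x$. It follows that $\Theta(x)$ is extreme and that $x$ is its only preimage.

We have shown that $X=\Theta^{-1}(\partial_e\Delta)$ and that $\Theta$ maps $X$ bijectively onto $\partial_e\Delta$. Since $L$ is compact, $\Theta$ is a closed map, and so is its restriction to the full preimage $X$. This restriction is thus a homeomorphism onto $\partial_e\Delta$.
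\end{proof}

To obtain a simple algebra we insert finite-dimensional representations of small trace, as in \cite{Go2,Vi}. The trace space is computed by an approximate intertwining, as in \cite{Tho}.

\begin{prop}\label{simple}
Let $B$ be a seed, and let $\Delta$ be obtained from $F=T(B)$ by adding vertices. Then there is a simple separable unital ASH algebra $A$ with $T(A)\cong\Delta$ which satisfies \eqref{var}.
\end{prop}

\begin{proof}
Let $\eps=1/100$. We construct integers $k_1<k_2<\cdots$ and algebras $A_n=P_n\oplus L_n$. Here $L_n$ is a direct sum of matrix algebras, one for each vertex added in $\Delta^{(n)}$. The algebra $P_n$ is the corner cut down by a projection $p_n\geq1_B$ in a matrix algebra over $B_{k_n}$, and all tracial states of $B_{k_n}$ take the same value $s_n$ on $p_n$. We start with $k_1=1$, $p_1=1_B$ and $L_1$ commutative.

The simplex $T_n=T(A_n)$ is the direct convex sum of $T(B_{k_n})$ and the added vertices. Restriction of traces gives a map $\Delta^{(n)}\to T_n$, and the retraction $\Delta^{(n+1)}\to\Delta^{(n)}$ induces a map $\rho_n:T_{n+1}\to T_n$. Since $F=\varprojlim T(B_k)$, we have $\Delta=\varprojlim(T_n,\rho_n)$ whatever the choice of the $k_n$.

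\emph{The connecting maps.} When $A_j$ has been constructed, fix dense sequences in the unit balls of $A_j$ and of $\Aff(T_j)$. Suppose that $A_1,\dots,A_n$ and the unital maps $\phi_j:A_j\to A_{j+1}$, $j<n$, are given. Let $\mathcal F_n\subset A_n$ consist of the images of the first $n$ terms of the sequences in $A_j$, $j\leq n$. Let $\mathcal G_n$ be a finite subset of the unit ball of $\Aff(T_n)$ which contains the pullbacks, along each of the two systems $(\rho_i)$ and $(\phi_i^*)$, of $\mathcal G_{n-1}$ and of the first $n$ terms of the sequences in $\Aff(T_j)$, $j\leq n$.

Since $A_n$ is subhomogeneous, it has a unital representation $\sigma_n$ of finite dimension $m_n$ which is faithful on $L_n$ and satisfies $\|\sigma_n(a)\|\geq\|a\|/2$ for $a\in\mathcal F_n$. By (S1), choose $k=k_{n+1}>k_n$ with $m_nt_k\leq2^{-n}\eps$. Let $p_{n+1}=p_n\oplus(1_{m_n}\otimes e_k)$. Then $s_{n+1}=s_n+m_nt_k\leq1+\eps$. Define the $P_{n+1}$-component of $\phi_n$ by
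\[
a=(a',a'')\longmapsto a'\oplus(\sigma_n(a)\otimes e_k).
\]

The normalized traces of finite-dimensional representations are dense in $T_n$. So for each vertex $v$ added in $\Delta^{(n+1)}$ there is a unital finite-dimensional representation of $A_n$ which contains $\sigma_n$ and whose normalized trace agrees with $\rho_n(v)$ to within $2^{-n}$ on $\mathcal G_n$. These representations define $L_{n+1}$ and the remaining components of $\phi_n$. Let $A=\varinjlim(A_n,\phi_n)$.

\emph{Simplicity.} The maps $\phi_n$ are injective. If $\sigma_n(a)\neq0$, then $\phi_n(a)$ is full in $A_{n+1}$, because $e_k$ is full. A nonzero ideal of $A$ contains an element $a$ of norm one from some $A_j$. Take a term $b$ of the dense sequence in $A_j$ with $\|a-b\|<1/4$. For large $n$ we have $\|\sigma_n(b)\|>3/8$, so $\sigma_n(a)\neq0$. Hence the ideal is $A$.

\emph{Traces.} For $\tau\in T(B_{k_{n+1}})\subset T_{n+1}$ we have
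\begin{equation}\label{shift}
\phi_n^*(\tau)=(1-\kappa_n)\rho_n(\tau)+\kappa_n\operatorname{tr}\circ\sigma_n,\qquad\kappa_n=1-s_n/s_{n+1}\leq2^{-n}\eps .
\end{equation}
Together with the choice made at the vertices, this gives $\|f\circ\phi_n^*-f\circ\rho_n\|\leq2^{-n}$ for $f\in\mathcal G_n$. Thus for $(\tau_n)\in T(A)=\varprojlim(T_n,\phi_n^*)$ the limits
\[
\tau_j'=\lim_m\rho_j\rho_{j+1}\cdots\rho_{m-1}(\tau_m)
\]
exist. They define a continuous affine map $T(A)\to\Delta$, and $|f(\tau_n')-f(\tau_n)|\leq2^{1-n}$ for $f\in\mathcal G_n$. The same formula with the two systems interchanged defines a map $\Delta\to T(A)$, and the last estimate shows that the two maps are mutually inverse.

\emph{The obstruction.} Let $a=(a',a'')\in A_n$ be a self-adjoint contraction. Put $q=1_B\in P_n$ and $b=qa'q\in B_{k_n}$. By (S2) there are $\tau\in T(B)$ and $\lambda\in[-1,1]$ with $\tau((b-\lambda q)^2)=0$. Let $\tau_m\in T(B_{k_m})\subset T_m$ be the restriction of $\tau$, and put $x=a-\lambda1$. Then $\|x\|\leq2$, $\tau_n((qxq)^2)=0$ and $\tau_n(1-q)\leq\eps$. So
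\[
\tau_n(x^2)=\tau_n((qxq)^2)+\tau_n(qx(1-q)xq)+\tau_n((1-q)x^2(1-q))\leq8\eps .
\]
By \eqref{shift}, $\|\tau_{m+1}\circ\phi_m-\tau_m\|\leq2^{1-m}\eps$. Hence the $\tau_m$ converge on each $A_j$ and define $\tilde\tau\in T(A)$ with $\|\tilde\tau|_{A_n}-\tau_n\|\leq2\eps$. Therefore
\[
\tilde\tau(a^2)-\tilde\tau(a)^2\leq\tilde\tau(x^2)\leq16\eps<\tfrac12 .
\]
The self-adjoint contractions of $\bigcup_nA_n$ are dense in those of $A$, so \eqref{var} follows.
\end{proof}

\section{Proof of the Main Result}

\begin{proof}[Proof of Theorem \ref{pos}]
By Proposition \ref{Cspace}, $\partial_eT(A)$ is a countable union of McDuff sets. By Proposition \ref{union}, $T(A)$ is a McDuff set. So $A$ is uniformly McDuff and has uniform property $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{neg}]
Let $D$ and $B$ be the seeds of Proposition \ref{seeds}. If $X$ contains a Hilbert cube, then it contains a closed copy of the compact metrizable space $K\cong\partial_eT(D)$. If $X$ is not $\sigma$-compact, then by Hurewicz's theorem it contains a closed copy of $\mathbb N^{\mathbb N}$ \cite[Theorem 7.10]{Ke}. Every zero-dimensional Polish space embeds in $\mathbb N^{\mathbb N}$ as a closed subset \cite[Theorem 7.8]{Ke}, so $X$ then contains a closed copy of $\partial_eT(B)$.

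In either case, Propositions \ref{haydon} and \ref{simple} give a simple separable unital ASH algebra $A$ with $\partial_eT(A)\cong X$ which satisfies \eqref{var}. It is infinite-dimensional, since it is simple and has more than one tracial state.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $A$ as in (1) and $\tau$ extreme, $\pi_\tau(A)''\cong\mathcal R$ by Connes' theorem \cite{Co}, and $\mathcal R$ is McDuff. So Theorem \ref{pos} gives (2)$\Rightarrow$(1). ASH algebras are nuclear, so Theorem \ref{neg} gives (1)$\Rightarrow$(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Zst}]
The implication (1)$\Rightarrow$(2) is due to R{\o}rdam \cite{Ro}, and (2)$\Rightarrow$(3) is immediate. By Connes' theorem and the proof of Theorem \ref{pos}, $T(A)$ is a McDuff set. So Theorem \ref{SI} gives (3)$\Rightarrow$(1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{bundle}]
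Let $\mathcal M$ be a strictly separable W*-bundle over $X$ with fibres $\mathcal R$. Let $A\subset\mathcal M$ be a separable unital C*-subalgebra which contains $C(X)$ and is dense in the uniform $2$-norm. The fibre traces embed $X$ in $\partial_eT(A)$, and each of them generates $\mathcal R$. If $X$ has property C, then it is a McDuff set by Proposition \ref{Cspace}. So for every $k$ the bundle $\mathcal M$ admits unital embeddings of $M_k$ which are approximately multiplicative and approximately central in the uniform $2$-norm. By \cite[Theorem 15]{Oz}, this implies that $\mathcal M$ is trivial.

If $X$ contains a Hilbert cube, take $A$ from Theorem \ref{neg}. Its extreme boundary $X$ is compact. By \cite[Theorem 3]{Oz}, the uniform tracial completion of $A$ is then a strictly separable W*-bundle over $X$ with fibres $\pi_\tau(A)''\cong\mathcal R$. If it were trivial, it would contain a self-adjoint unitary of trace zero in every fibre. Approximating this unitary in the uniform $2$-norm by self-adjoint contractions from $A$ would contradict \eqref{var}.
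\end{proof}

\end{document}
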